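\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}

\begin{document}

\title{Finiteness of inequalities for subspace arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finitely many linear inequalities imply all those satisfied by rank functions of arrangements of $n$ subspaces if and only if $n\le 6$.
For six subspaces we prove that the cone generated by the rank functions is rational polyhedral.
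For seven subspaces we give an explicit infinite family of inequalities, which shows that this cone is not even semialgebraic.
Both results hold over any field and over any class of fields.
Finiteness was previously known to hold for $n\le5$ and to fail for $n\ge 20$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries}

Write $[n]=\{1,\dotsc,n\}$. A \textbf{subspace arrangement} over a field $\kk$ is a list $V_1,\dotsc,V_n$ of subspaces of a finite dimensional $\kk$-vector space $V$. Its \textbf{rank function} is
\[
\rk(A)=\dim\sum_{i\in A}V_i \qquad (A\subseteq[n]).
\]
This function is monotone and submodular, hence a polymatroid, and the polymatroids arising in this way are called \textbf{realizable}. As $\rk(\emptyset)=0$, we view $\rk$ as a point of $\mathbb{R}^{2^n-1}$. For subspaces of $V$ we abbreviate
\[
\gen{Y_1,\dotsc,Y_r}=\dim(Y_1+\dots+Y_r),\qquad
\gen{X\mid Y_1,\dotsc,Y_r}=\gen{X,Y_1,\dotsc,Y_r}-\gen{Y_1,\dotsc,Y_r}.
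\]
The second number is the codimension of $X\cap(Y_1+\dots+Y_r)$ in $X$.

\subsection{The realizable cone}

Fix a nonempty class of fields, for example one field or all fields. Let $\cR_n$ be the convex cone generated by the rank functions of arrangements of $n$ subspaces over these fields; no closure is taken. An \textbf{inequality} for $n$ subspaces is an element of the dual cone $\cR_n^\vee$, and it is \textbf{irreducible} if it spans an extremal ray. Substituting sums of some of the $V_i$ into an inequality for $k$ subspaces gives an inequality for $n$ subspaces. An inequality is \textbf{independent} of those for fewer subspaces if it is not a sum of such substitutions with $k<n$.

The first inequality beyond the polymatroid axioms is due to Ingleton \cite{Ing}, and together with those axioms it describes $\cR_4$ \cite{HRSV}. Kinser \cite{Kin} found, for each $n\ge4$, one irreducible inequality independent of those for fewer subspaces, and asked whether $\cR_n$ is closed and whether it is polyhedral. Dougherty, Freiling and Zeger \cite{DFZ} determined $\cR_5$ by computer, and asked whether finitely many inequalities suffice for each $n$. For $n=6$, Dougherty's partial computations \cite{Dou} produced more than a billion irreducible inequalities. Recently Sun \cite{Sun} showed that for $n\ge20$ the cone $\cR_n$ is not closed, and that its closure is neither polyhedral nor semialgebraic. This left the finiteness question open for $6\le n\le 19$, and we settle all of these cases.

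To state the new inequalities, name seven subspaces $Z,A_0,A_1,B_0,B_1,C_0,C_1$ and put
\begin{align*}
q_s&=\sum_{i,j\in\{0,1\}}\gen{Z\mid A_s,B_i,C_j}\qquad(s=0,1),\\
\sigma&=\sum_{X\in\{A,B,C\}}\bigl(\gen{X_0\mid X_1,Z}+\gen{X_1\mid X_0,Z}\bigr)\\
&\qquad+\gen{A_0\mid B_0,C_0,Z}+\gen{B_0\mid A_0,C_0,Z}+\gen{C_0\mid A_0,B_0,Z},\\
\mathsf p&=q_0-2\gen{Z},\qquad\qquad \mathsf r=\gen{Z}-\gen{Z\mid A_0,B_0,C_0},\\
\mathsf h&=\sum_{s=0}^1\gen{Z\mid A_s,B_0,B_1,C_0,C_1}+8\gen{Z}-2q_0-2q_1+10\gen{Z\mid A_0,A_1}+20\sigma .
\end{align*}
Each of these is a linear function of the rank function.

\begin{theorem}\label{thm:main}
The following hold for every nonempty class of fields.
\begin{enumerate}[(a)]
\item If $n\le6$, then $\cR_n$ is a rational polyhedral cone. In particular it is closed, and there are only finitely many irreducible inequalities up to scaling.
\item For every integer $m\ge1$, every arrangement of seven subspaces satisfies
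\begin{equation}\label{eq:main}
m\,\mathsf p\le \mathsf r+m(m+1)\,\mathsf h .
\end{equation}
For every integer $d\ge1$, over every field, there is an arrangement with $(\mathsf p,\mathsf r,\mathsf h)=(2d,\,d^2-d,\,1)$. It gives equality in \eqref{eq:main} when $d=m$ or $d=m+1$.
\item If $n\ge7$, then neither $\cR_n$ nor its closure is semialgebraic, and there are infinitely many irreducible inequalities up to scaling. For $n=7$, all but finitely many of them are independent of the inequalities for fewer subspaces.
\end{enumerate}
\end{theorem}

Part (a) is proved by expressing every arrangement of six subspaces as the cone of a map between direct sums of finitely many fixed complexes. We use the construction of cluster tilting subcategories due to Amiot \cite{Ami} and Iyama \cite{Iya}, and the silting reduction of Iyama and Yang \cite{IY}; the cases we need are proved below. The passage from there to a polyhedral cone is in the spirit of Crawley-Boevey \cite{CB}, and rests on a theorem about spaces of matrices from \cite{IQS}.

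In part (b), the seven subspaces encode four idempotents satisfying $e_{00}+e_{11}=e_{01}+e_{10}$. This is the relation of a deformed preprojective algebra of type $\widetilde D_4$ \cite{CBH}, and Lemma \ref{lem:string} is a quantitative form of the Coxeter functor of Gelfand and Ponomarev \cite{GP}. The strategy of playing a family of inequalities with error terms against a family of examples was used by Mat\'u\v{s} \cite{Mat} for entropy and by Sun \cite{Sun} for subspaces.

\section{Operations on arrangements and modules}\label{sect:operations}

In this section and the next, $n=6$ and $\kk$ is algebraically closed. See \cite{Hap} for background on derived categories of finite dimensional algebras.

Let $\Lambda$ be the incidence algebra of the poset of subsets of $[6]$. A $\Lambda$-module $M$ consists of finite dimensional spaces $M_A$ and compatible maps $M_B\to M_A$ for $A\subseteq B$. Subspaces $U_1,\dotsc,U_6$ of a space $W$ give the module with $M_\emptyset=W$ and $M_A=\bigcap_{i\in A}U_i$, which we call an \textbf{arrangement module}. Taking $W=V^*$ and $U_i=V_i^\perp$, we see that the realizable polymatroids over $\kk$ are exactly the functions
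\begin{equation}\label{eq:rank}
A\mapsto\dim M_\emptyset-\dim M_A
\end{equation}
with $M$ an arrangement module.

The indecomposable projective $T_A$ has a copy of $\kk$ at each subset of $A$, and the indecomposable injective $J_A$ has a copy of $\kk$ at each superset of $A$. Thus $\Hom(T_A,M)=M_A$ and $\Hom(M,J_A)=M_A^*$. Let $S_A$ be the simple module at $A$. Since the augmented chain complex of a nonempty simplex is exact, we obtain two Koszul resolutions: $S_A$ has a projective resolution by the $T_B$ with $B\subseteq A$, and $T_A$ has an injective resolution, functorial in $A$, by the $J_B$ with $B\cap A=\emptyset$. The second one shows that $\Ext^j(M,T_A)^*$ is the $j$th homology of the complex with terms
\begin{equation}\label{eq:koszul}
\bigoplus_{B\cap A=\emptyset,\ |B|=j}M_B
\end{equation}
and the simplicial boundary maps.

\begin{lemma}\label{lem:vanish}
\begin{enumerate}[(a)]
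\item A module $M$ is isomorphic to an arrangement module if and only if $\Hom(S_A,M)=0$ for $|A|\ge1$ and $\Ext^1(S_A,M)=0$ for $|A|\ge2$.
\item If $M$ is an arrangement module, then $\Ext^j(M,T_A)=0$ for $j\ge\max\{1,5-|A|\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The groups $\Ext^*(S_A,M)$ are computed by
\[
M_A\to\bigoplus_{i\in A}M_{A\setminus i}\to\bigoplus_{\{i,j\}\subseteq A}M_{A\setminus\{i,j\}}\to\cdots .
\]
For $|A|=1$ the condition says that $M_A$ embeds in $M_\emptyset$. For $|A|\ge2$ it says, by induction on $|A|$, that $M_A$ maps isomorphically onto $\bigcap_{i\in A}M_{A\setminus i}$.

(b) Up to signs, the complex \eqref{eq:koszul} is the one just displayed, with $A$ replaced by its complement $A^c$. So $\Ext^j(M,T_A)^*\cong\Ext^{6-|A|-j}(S_{A^c},M)$, and (a) applies.
\end{proof}

Let $\cD$ be the bounded derived category of $\Lambda$, which we identify with the homotopy category of bounded complexes of projectives. It is a Krull--Schmidt category. We write $\add G$ for the direct summands of finite direct sums of copies of $G$, and we call $K$ the \textbf{fibre} of $U\to X$ if there is a triangle $K\to U\to X\to K[1]$.

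Let $\Gamma$ be the incidence algebra of the subsets of size at most $2$. Its indecomposable projectives are the $T_A$ with $|A|\le2$, so its bounded derived category $\cD'$ is a full subcategory of $\cD$. A module supported on sets of size at most $r$ has projective dimension at most $r$. In particular, $\Gamma$ has global dimension $2$.

Put $Q=\bigoplus_{|A|\ge3}T_A$. Then $\Hom(Q,Y[j])=0$ for all $Y\in\cD'$ and all $j$. In a complex $X$ of projectives, the summands in $\add Q$ form a subcomplex $X^+$. The quotient $\pi X=X/X^+$ defines an exact functor $\pi\colon\cD\to\cD'$, and $\Hom(X,Y)=\Hom(\pi X,Y)$ for $Y\in\cD'$. Set
\[
\cZ=\{X\in\cD \mid \Hom(Q,X[j])=0=\Hom(X,Q[j])\text{ for all }j>0\}.
\]
The following is a case of silting reduction \cite{IY}.

\begin{lemma}\label{lem:lift}
\begin{enumerate}[(a)]
\item Every object of $\cD'$ is isomorphic to $\pi X$ for some $X\in\cZ$.
\item Suppose that $X\in\cZ$ and that $\Hom(Q,Y[j])=0$ for all $j>0$. Then $\Hom(X,Y)\to\Hom(\pi X,\pi Y)$ is surjective, and each map in its kernel factors through $\add Q$.
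\end{enumerate}
\end{lemma}
\begin{proof}
(a) Start with $X$ equal to the given object. Suppose that $j>0$ is maximal with $\Hom(X,Q[j])\neq0$, and replace $X$ by the fibre of the map $X\to Q^r[j]$ given by a basis of this space. This does not change $\pi X$. Since $\Hom(Q,Q[i])=0$ for $i\ne0$, the new object has $\Hom(X,Q[i])=0$ for $i\ge j$, and still has $\Hom(Q,X[i])=0$ for $i>0$. Repeat until $X\in\cZ$.

(b) We have $\Hom(Q,Y^+[j])=\Hom(Q,Y[j])=0$ for $j>0$. Hence the minimal complex representing $Y^+$ lies in degrees $\le0$, and its terms are in $\add Q$. As $X\in\cZ$, it follows that $\Hom(X,Y^+[1])=0$, and that every map $X\to Y^+$ factors through the term in degree $0$. Now apply $\Hom(X,-)$ to the triangle $Y^+\to Y\to\pi Y\to Y^+[1]$.
\end{proof}

Let $\nu$ be the derived Nakayama functor of $\Gamma$. It is an autoequivalence of $\cD'$ which takes projectives to injectives and satisfies $\Hom(X,Y)^*\cong\Hom(Y,\nu X)$. Put $\bS=\nu[-2]$, so that
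\begin{equation}\label{eq:serre}
H^i(\bS X)_A=\Hom(X,T_A[2-i])^*\qquad(|A|\le2).
\end{equation}
Write $\cD'_{\ge r}$ and $\cD'_{\le r}$ for the objects with cohomology in degrees $\ge r$ and $\le r$. If a module $Y$ has projective dimension at most $r$, then $\bS Y\in\cD'_{\ge2-r}$. Since $\Gamma$ has global dimension $2$, the functor $\bS$ preserves $\cD'_{\ge0}$, and dually $\bS^{-1}$ preserves $\cD'_{\le0}$. For a $\Gamma$-module $Y$ set $\Theta Y=H^0(\bS Y)$. Then $H^0(\bS X)=\Theta H^0(X)$ for $X\in\cD'_{\ge0}$.

The operation $\Theta$ is quite concrete. Call an ordered pair $e=ij$ of distinct elements of $[6]$ an \textbf{edge}. By \eqref{eq:koszul} and \eqref{eq:serre}, $(\Theta Y)_\emptyset$ is the space of families
\[
x(ij)=-x(ji)\in Y_{\{i,j\}}\quad\text{such that}\quad\sum_{j\ne i}x(ij)=0\text{ in }Y_{\{i\}}\text{ for each }i,
\]
and $(\Theta Y)_A$ is the subspace on which $x(e)=0$ for all edges $e$ meeting $A$. So $\Theta Y$ is always the restriction to $\Gamma$ of an arrangement module. Let $T'_I$ denote the restriction of $T_I$ to $\Gamma$.

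\begin{lemma}\label{lem:theta}
If $Y$ is the restriction of an arrangement module $M$, then
\[
\Theta^3Y\cong\bigoplus_{|I|=3}T'_{I^c}\otimes M_I .
\]
\end{lemma}
\begin{proof}
Unwinding the definition, $(\Theta^3Y)_\emptyset$ consists of the functions $x(e_1,e_2,e_3)\in W$ of three edges which change sign when an edge is reversed and satisfy:
\begin{enumerate}[(i)]
\item $\sum_{j\neq i} x(\dotsc,ij,\dotsc)=0$ in each of the three positions, for each $i$;
\item $x(e_1,e_2,e_3)=0$ if $e_2$ meets $e_1$ or $e_3$;
\item $x(e_1,e_2,e_3)\in U_i$ for $i\in e_3$.
\end{enumerate}
The $i$th subspace is defined by the vanishing of $x(e_1,e_2,e_3)$ whenever $i\in e_1$.

Orient each triple $I$ cyclically. Let $c_I(e)=\pm1$ for $e\subseteq I$, according to the orientation, and let $c_I(e)=0$ otherwise. For $w\in M_I$, the function
\[
x_{I,w}(e_1,e_2,e_3)=c_I(e_1)\,c_{I^c}(e_2)\,c_I(e_3)\,w
\]
satisfies (i)--(iii). We show that every $x$ is a sum of such functions.

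If $e_1$ and $e_3$ are disjoint, then (ii) leaves only one pair for $e_2$, and (i) in the middle position gives $x(e_1,e_2,e_3)=0$.

If $e_1\cup e_3=I$ is a triple, then (i) and (ii) give $x(e_1,e_2,e_3)=c_{I^c}(e_2)\,y(e_1,e_3)$ for some $y(e_1,e_3)\in W$. Suppose that $I=\{1,2,3\}$, in this cyclic order. By (i) and (ii),
\[
x(12,45,31)+x(12,45,32)+x(12,45,36)=0,
\]
and the last term vanishes by the previous paragraph. Thus $y(12,31)=y(12,23)$. The same argument applies after a cyclic shift, and also in the first position. Therefore $y$ takes a single value $w_I$ on the six ordered pairs of distinct positively oriented edges of $I$. By (iii) we have $w_I\in M_I$.

The difference $x-\sum_I x_{I,w_I}$ now vanishes unless $e_1$ and $e_3$ have the same endpoints, and so it vanishes identically by (i) in the last position. Each $w_I$ is, up to sign, a value of $x$, and $e_1$ can be taken to be any edge of $I$. So the decomposition is unique, and $x$ lies in the $i$th subspace exactly when $w_I=0$ for all $I\ni i$.
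\end{proof}

\section{Proof of Theorem: six subspaces}\label{sect:six}

\subsection{Resolution of an arrangement}

We first resolve $\pi M$ in $\cD'$, and then lift the resolution to $\cD$. Put
\[
\Gamma_r=\bS^{-r}\Gamma,\qquad G_0=\Gamma_0\oplus\dots\oplus\Gamma_5 .
\]
For $r\le l$ we have $\Hom(\Gamma_r,\Gamma_l[1])=H^1(\bS^{r-l}\Gamma)=0$. For $r>l$, duality gives $\Hom(\Gamma_r,\Gamma_l[1])^*\cong\Hom(\Gamma_l,\Gamma_{r-1}[1])=0$. Hence $\Hom(G_0,G_0[1])=0$.

For each triple $I$, define $N_I\in\cD'$ by requiring $\nu N_I$ to be the minimal injective copresentation of $T'_I$, placed in degrees $-1$ and $0$. Put $G'=G_0\oplus\bigoplus_I\bS^{-5}N_I$.

\begin{prop}\label{prop:small}
Let $M$ be an arrangement module and $X=\pi M$. Let $U\to X$ be the evaluation map from $U=G_0\otimes_\kk\Hom(G_0,X)$. Then its fibre $K$ lies in $\add G'$.
\end{prop}
\begin{proof}
(1) We first compute $\bS^6X$ in degrees $\le0$. By \eqref{eq:serre}, $H^i(\bS X)_A=\Ext^{2-i}(M,T_A)^*$. For $i<0$, Lemma \ref{lem:vanish} shows that this vanishes unless $|A|\le 2+i$. So $H^i(\bS X)$ is zero for $i<-2$, is projective for $i=-2$, and has projective dimension at most $1$ for $i=-1$. It follows that $\bS^2X\in\cD'_{\ge0}$. Therefore $\bS^6X\in\cD'_{\ge0}$, and by Lemma \ref{lem:theta} the module
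\[
Y=H^0(\bS^6X)=\Theta^3\bigl(\Theta H^0(\bS^2X)\bigr)
\]
is a direct sum of modules $T'_I$ with $|I|=3$.

(2) The map $\Hom(G_0,U)\to\Hom(G_0,X)$ is onto and $\Hom(G_0,U[1])=0$. Thus $\Hom(G_0,K[1])=0$, which means that
\[
H^1(\bS^rK)=0\qquad(0\le r\le5).
\]
Since $U$ and $X$ lie in $\cD'_{\le0}$, the case $r=0$ gives $K\in\cD'_{\le0}$.

(3) We claim that if $L\in\cD'_{\le0}$ and $H^1(\bS L)=0$, then $L$ is the direct sum of a projective module and an object $L'$ with $\bS L'\in\cD'_{\le0}$. Indeed, $\nu L$ is a complex of injectives in degrees $\le0$ with $H^{-1}(\nu L)=0$. The module $H^0(\nu L)$ is the cokernel of a map between injectives, so it is injective, because the global dimension is $2$. It splits off from $\nu L$, since the obstruction lies in groups $\Ext^j$ with $j\ge3$. The complement lies in $\cD'_{\le-2}$. Applying $\nu^{-1}$ proves the claim.

By (2) we can use the claim five times in succession, obtaining
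\[
K\cong K_0\oplus\bS^{-5}L\quad\text{with}\quad K_0\in\add G_0,\quad L\in\cD'_{\le0}.
\]

(4) We have $\bS\Gamma\in\cD'_{\ge2}$, and so $\bS^6G_0\in\cD'_{\ge2}$. Hence, for $i\le1$,
\[
H^i(\bS L)\cong H^i(\bS^6K)\cong H^{i-1}(\bS^6X).
\]
By (1), $\nu L$ has no cohomology below degree $-1$, and $H^{-1}(\nu L)\cong Y$. Its minimal representative by injectives therefore has two terms, in degrees $-1$ and $0$. Such a complex is the direct sum of the minimal injective copresentation of $Y$ and an injective module in degree $0$. So $L\in\add(\Gamma\oplus\bigoplus_IN_I)$, and $K\in\add G'$.
\end{proof}

\begin{prop}\label{prop:res}
There is an object $G\in\cD$ such that every arrangement module is the cone of a map between two objects of $\add G$. The total dimension of the cohomology of $G$, and the degrees in which it lies, are bounded independently of $\kk$.
\end{prop}
\begin{proof}
Use Lemma \ref{lem:lift}(a) to choose $\widetilde G_0,\widetilde G'\in\cZ$ lifting $G_0$ and $G'$, and put $G=\widetilde G_0\oplus\widetilde G'\oplus Q$. Let $M$ be an arrangement module. By Lemma \ref{lem:lift}(b), the map $U\to\pi M$ of Proposition \ref{prop:small} lifts to a map $\widetilde G_0^{\,r}\to M$. Add to it the evaluation map $Q\otimes_\kk\Hom(Q,M)\to M$. We obtain a triangle
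\[
\widetilde K\to\widetilde U\to M\to\widetilde K[1]
\]
with $\widetilde U\in\cZ\cap\add G$ and $\pi\widetilde K\cong K$.

The map $\Hom(Q,\widetilde U)\to\Hom(Q,M)$ is onto, so $\Hom(Q,\widetilde K[j])=0$ for $j>0$. Lemma \ref{lem:vanish} gives $\Hom(M,Q[j])=0$ for $j\ge2$, so also $\Hom(\widetilde K,Q[j])=0$ for $j>0$. Thus $\widetilde K\in\cZ$.

By Proposition \ref{prop:small}, the identity of $K$ factors through some $(G')^t$. Lift the two factors to maps $u\colon\widetilde K\to(\widetilde G')^t$ and $v\colon(\widetilde G')^t\to\widetilde K$. By Lemma \ref{lem:lift}(b), $1-vu$ factors through $\add Q$. Hence $\widetilde K\in\add(\widetilde G'\oplus Q)$, which proves the first statement.

For the second, let $\|X\|$ be the total dimension of the cohomology of $X$. The Koszul resolutions give $\sum_j\dim\Ext^j(S_A,S_B)\le1$, and so
\begin{equation}\label{eq:size}
\sum_j\dim\Hom(X,Y[j])\le\|X\|\,\|Y\| .
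\end{equation}
Hence $\nu^{-1}$ multiplies $\|X\|$ by at most an absolute constant, and so does each step in the proof of Lemma \ref{lem:lift}(a). The cohomology of $G'$ lies in a range of degrees independent of $\kk$. This bounds the number of those steps and the shifts of $Q$ that occur in them.
\end{proof}

\subsection{Finiteness of the inequalities}

We use the following theorem \cite[\S1.2]{IQS}. Let $\kk$ be infinite, let $E$ and $F$ be finite dimensional, and let $\cB\subseteq\Hom(E,F)$ be a linear subspace. Write $\cB E'$ for the span of the images of a subspace $E'\subseteq E$. Then $\cB\otimes\mathrm{Mat}_m(\kk)$ contains an injective map for some $m\geq 1$ if and only if
\begin{equation}\label{eq:hall}
\dim E'\le\dim\cB E'\qquad\text{for every subspace }E'\subseteq E.
\end{equation}
The reference treats $\dim E=\dim F$. The general case follows by adding to $E$ a summand $E_0$ of dimension $\dim F-\dim E$, and adding $\Hom(E_0,F)$ to $\cB$. Any $m$ that works can be replaced by a multiple.

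\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We begin with a single algebraically closed field $\kk$. Let $G_1,\dotsc,G_r$ be the indecomposable summands of $G$, and write $G^a=\bigoplus_sG_s^{a_s}$ for $a\in\mathbb{N}^r$. Consider the cone $C_f$ of a map $f\colon G^a\to G^b$. By Lemma \ref{lem:vanish}, $C_f$ is isomorphic to an arrangement module if and only if $\Hom(X,C_f)=0$ for $X$ in the list
\[
T_A[j]\ \ (j\ne0),\qquad S_A\ \ (|A|\ge1),\qquad S_A[-1]\ \ (|A|\ge2).
\]
Only a bounded range of $j$ matters, so we may take the list to be finite.

The condition $\Hom(X,C_f)=0$ says that $\Hom(X,f)$ is surjective and $\Hom(X,f[1])$ is injective. After transposing the first map, each of these asserts the injectivity of a map of the shape
\[
\bigoplus_sE_s^{a_s}\longrightarrow\bigoplus_tF_t^{b_t},
\]
possibly with $a$ and $b$ interchanged. This map depends linearly on $f$, and as $f$ varies it ranges over a space
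\[
\cB=\bigoplus_{s,t}\cB_{st}\otimes\mathrm{Mat}_{b_t\times a_s}(\kk),\qquad\cB_{st}\subseteq\Hom(E_s,F_t),
\]
where $E_s$, $F_t$ and $\cB_{st}$ do not depend on $(a,b)$. Replacing $(a,b)$ by $(ma,mb)$ replaces $\cB$ by $\cB\otimes\mathrm{Mat}_m(\kk)$.

The space $\cB$ is stable under right multiplication by $\prod_s\mathrm{Mat}_{a_s}(\kk)$. So it is enough to test \eqref{eq:hall} on subspaces stable under this algebra, which have the form $\bigoplus_s(E'_s)^{a_s}$. Thus \eqref{eq:hall} is equivalent to
\begin{equation}\label{eq:sigma}
\sum_sa_s\dim E'_s\le\sum_tb_t\dim\Bigl(\sum_s\cB_{st}E'_s\Bigr)\qquad\text{for all choices of }E'_s\subseteq E_s .
\end{equation}
The coefficients here are bounded nonnegative integers, so only finitely many distinct inequalities occur. Collecting them for all $X$ in the list, we obtain a rational polyhedral cone $\Sigma\subseteq\mathbb{R}_{\ge0}^{2r}$.

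If some $C_f$ is an arrangement module, then $(a,b)\in\Sigma$. Conversely, let $(a,b)$ be an integral point of $\Sigma$. For a suitable $m$, each of our finitely many injectivity conditions holds on a nonempty Zariski open subset of $\Hom(G^{ma},G^{mb})$. These subsets have a common point $f$, and then $C_f$ is an arrangement module.

Whenever $C_f$ is a module, its dimension vector is an Euler characteristic. So its rank function \eqref{eq:rank} is $\lambda(a,b)$, for a fixed linear map $\lambda$ with integer coefficients. By Proposition \ref{prop:res}, every rank function over $\kk$ lies in $\lambda(\Sigma)$. We have just seen that the image of each integral point of $\Sigma$ has a realizable positive multiple. Therefore the cone $\cR_6$ for the field $\kk$ equals $\lambda(\Sigma)$, which is rational polyhedral.

By Proposition \ref{prop:res} and \eqref{eq:size}, the number $r$ and the coefficients of $\lambda$ and of \eqref{eq:sigma} are bounded independently of $\kk$. So only finitely many different cones $\lambda(\Sigma)$ arise as $\kk$ varies.

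An arbitrary field has the same cone as its algebraic closure. Indeed, extension of scalars preserves rank functions. Conversely, an arrangement over the closure is defined over a finite extension, and restriction of scalars multiplies its rank function by the degree. For any class of fields, $\cR_6$ is thus a finite sum of rational polyhedral cones, and so is itself rational polyhedral. Finally, $\cR_n$ is a coordinate projection of $\cR_6$ when $n<6$.
\end{proof}

\section{Proof of Theorem: seven subspaces}\label{sect:seven}

\subsection{Validity of the inequalities}

Fix subspaces $Z,A_0,A_1,B_0,B_1,C_0,C_1$ over any field. Let $Y$ be the space of tuples
\[
y=(a_0,a_1,b_0,b_1,c_0,c_1)\in A_0\times A_1\times B_0\times B_1\times C_0\times C_1
\]
for which $a_1-a_0$, $b_1-b_0$, $c_1-c_0$ and $a_0+b_0+c_0$ all lie in $Z$. Number the four pairs $(i,j)\in\{0,1\}^2$ by $t=1,\dotsc,4$, with $t=3$ standing for $(0,0)$, and put $\varepsilon_t=(-1)^{i+j}$. For $s=0,1$ define linear maps $Y\to Z$ by
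\[
L_{st}(y)=a_s+b_i+c_j,\qquad x(y)=a_1-a_0 .
\]
They satisfy
\begin{equation}\label{eq:affine}
L_{1t}-L_{0t}=x,\qquad\sum_t\varepsilon_tL_{st}=0 .
\end{equation}
Let $E=Z^*$, and let $K^s_t\subseteq E$ be the kernel of the transpose $L_{st}^*$. Put
\[
\kappa=\dim\ker x^*,\qquad\eta_s=\dim\bigcap_tK^s_t,\qquad\delta=4\dim E-\sum_{s,t}\dim K^s_t+5\kappa .
\]

\begin{lemma}\label{lem:estimates}
We have $\dim K^s_t\ge\gen{Z\mid A_s,B_i,C_j}$ and $\eta_0+\eta_1+2\delta\le\mathsf h$.
\end{lemma}
\begin{proof}
The first statement holds because $\im L_{st}\subseteq Z\cap(A_s+B_i+C_j)$.

For each of the six subspaces $X$ other than $Z$, let $X^\circ$ be the projection of $Y$ to $X$. We claim that $X^\circ$ has codimension at most $\sigma$ in $X$. For $X=A_0$, first require $a_0\in B_0+C_0+Z$, and choose $b_0$ and $c_0$ linearly in $a_0$ so that $a_0+b_0+c_0\in Z$. Then require $a_0\in A_1+Z$, $b_0\in B_1+Z$ and $c_0\in C_1+Z$. The four requirements have codimensions bounded by four different terms of $\sigma$, and together they imply $a_0\in A_0^\circ$. For $X=A_1$, first require $a_1\in A_0+Z$, choose $a_0\equiv a_1\pmod Z$ linearly in $a_1$, and continue as before. The other cases are symmetric.

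Write the elements of $Z\cap(A_0+A_1)$ linearly in the form $a_1-a_0$. Those with $a_0\in A_0^\circ$ lie in $\im x$, so
\[
\kappa\le\gen{Z\mid A_0,A_1}+\sigma .
\]

Next we show that $S=\sum_t\im L_{st}$ contains every $z\in Z$ of the form $a+b_0+b_1+c_0+c_1$ with summands in $A_s^\circ,B_0^\circ,B_1^\circ,C_0^\circ,C_1^\circ$, respectively. Subtracting a suitable $L_{s3}(y)$ from $z$ reduces us to the case $a=0$. For each $y\in Y$, the difference of its two $B$-coordinates lies in $S$, as does the difference of its two $C$-coordinates. Subtracting such differences reduces us further to $b_1=c_1=0$. Now $z=b_0+c_0$ with $b_0\in B_1+Z$ and $c_0\in C_1+Z$. So $z=L_{s3}(y)$ for some $y=(0,0,b_0,b_1',c_0,c_1')\in Y$. As $\eta_s$ is the codimension of $S$ in $Z$, we conclude that
\[
\eta_s\le\gen{Z\mid A_s,B_0,B_1,C_0,C_1}+5\sigma .
\]
The bounds on $\dim K^s_t$ and $\kappa$ give $\delta\le4\gen{Z}-q_0-q_1+5\gen{Z\mid A_0,A_1}+5\sigma$. Adding up proves the second statement.
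\end{proof}

\begin{lemma}\label{lem:proj}
Fix $s\in\{0,1\}$. There are a subspace $E'\subseteq E$ of codimension at most $\delta$ and linear maps $\pi_t\colon E'\to K^{1-s}_t$ such that $\sum_t\pi_t=0$ and $\ker\pi_t=E'\cap K^s_t$. In particular, $\delta\ge0$.
\end{lemma}
\begin{proof}
By \eqref{eq:affine} we have $K^0_t\cap K^1_t\subseteq\ker x^*$. So $E''=\bigcap_t(K^0_t+K^1_t)$ has codimension at most $\delta-\kappa$ in $E$. Let $p_t$ be a projection of $K^0_t+K^1_t$ with kernel $K^s_t$ and image contained in $K^{1-s}_t$. For $e\in E''$ we have
\[
L_{st}^*e=L_{st}^*p_te=(L_{st}^*-L_{1-s,t}^*)p_te=(2s-1)\,x^*p_te .
\]
Multiply by $\varepsilon_t$ and sum over $t$. By \eqref{eq:affine}, the map $\sum_t\varepsilon_tp_t$ takes $E''$ into $\ker x^*$. Its kernel $E'$ thus has codimension at most $\kappa$ in $E''$, and we take $\pi_t=\varepsilon_tp_t$.
\end{proof}

Given subspaces $K_1,\dotsc,K_4$ of $E$, let $F_l(K_1,K_2,K_3,K_4)$ be the space of sequences $(e_1,\dotsc,e_l)$ in $E$ which satisfy, with $e_0=e_{l+1}=0$,
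\[
e_j\in K_{\rho(j)}\quad(1\le j\le l),\qquad e_j+e_{j+1}\in K_{\tau(j)}\quad(0\le j\le l).
\]
Here $(\rho(j),\tau(j))$ is $(1,4)$ for odd $j$ and $(2,3)$ for even $j$. Let $f^s_l$ be the largest dimension of $F_l$ over all orderings of the four subspaces $K^s_t$. Note that $f^s_0=0$.

\begin{lemma}\label{lem:string}
For $l\ge1$ we have $f^s_l\le f^{1-s}_{l-1}+l(\delta+\eta_s)$.
\end{lemma}
\begin{proof}
The conclusion of Lemma \ref{lem:proj} is unaffected by permuting the indices $t$, so it is enough to bound the dimension of $F_l(K^s_1,K^s_2,K^s_3,K^s_4)$. The sequences with every $e_j\in E'$ form a subspace of codimension at most $l\delta$. For such a sequence, put
\[
g_j=(-1)^j\pi_{\tau(j)}e_j=(-1)^{j+1}\pi_{\tau(j)}e_{j+1}\qquad(0\le j\le l).
\]
The two expressions agree because $e_j+e_{j+1}\in K^s_{\tau(j)}$. Thus $g_0=g_l=0$ and $g_j\in K^{1-s}_{\tau(j)}$. For $1\le j\le l$, three of the four vectors $\pi_te_j$ are
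\[
\pi_{\tau(j)}e_j=(-1)^jg_j,\qquad\pi_{\tau(j-1)}e_j=(-1)^jg_{j-1},\qquad\pi_{\rho(j)}e_j=0 .
\]
The four sum to zero, so $g_{j-1}+g_j=\pm\pi_{\rho(j-1)}e_j\in K^{1-s}_{\rho(j-1)}$. This says that
\[
(g_1,\dotsc,g_{l-1})\in F_{l-1}(K^{1-s}_4,K^{1-s}_3,K^{1-s}_2,K^{1-s}_1).
\]
If all the $g_j$ vanish, then so do all the $\pi_te_j$, and each $e_j$ lies in $\bigcap_tK^s_t$. So the linear map $(e_j)\mapsto(g_j)$ has kernel of dimension at most $l\eta_s$.
\end{proof}

\begin{proof}[Proof of the inequality \eqref{eq:main}]
The space $F_{2m}(K^0_1,\dotsc,K^0_4)\subseteq E^{2m}$ is cut out by $m+1$ conditions of membership in $K^0_3$, and $m$ conditions of membership in each of the other three subspaces. Counting dimensions and using Lemma \ref{lem:estimates}, we get
\[
f^0_{2m}\ge m\Bigl(\sum_t\dim K^0_t-2\dim E\Bigr)-\bigl(\dim E-\dim K^0_3\bigr)\ge m\,\mathsf p-\mathsf r .
\]
On the other hand, applying Lemma \ref{lem:string} $2m$ times gives
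\[
f^0_{2m}\le m(2m+1)\delta+m(m+1)\eta_0+m^2\eta_1\le m(m+1)(2\delta+\eta_0+\eta_1).
\]
By Lemma \ref{lem:estimates}, this is at most $m(m+1)\,\mathsf h$.
\end{proof}

\subsection{Sharpness of the inequalities}

We now construct the arrangements in Theorem \ref{thm:main}(b), over an arbitrary field $\kk$. On the polynomial ring $\kk[u]$ define linear operators by
\[
\omega(u^a)=(-1)^au^a,\qquad
D_0(u^a)=\begin{cases}u^a-u^{a+1}&a\text{ odd},\\0&a\text{ even},\end{cases}
\qquad D_1=D_0+u,
\]
where $u$ acts by multiplication. Checking on monomials, we find that $\omega^2=1$, $D_i^2=D_i$ and $D_i\omega+\omega D_i=\omega-1$. Hence the four operators
\[
e_{ij}=D_i\otimes1+\omega\otimes D_j\qquad(i,j\in\{0,1\})
\]
on $\kk[u]\otimes\kk[u]$ are idempotent:
\[
e_{ij}^2=D_i\otimes1+(\omega-1)\otimes D_j+1\otimes D_j=e_{ij}.
\]
Moreover $e_{ij}=e_{00}+i\alpha+j\beta$, where $\alpha=u\otimes1$ and $\beta=\omega\otimes u$.

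None of these operators lowers the total degree. So they act on the quotient $N$ of $\kk[u]\otimes\kk[u]$ by the span of the monomials of degree at least $2d-1$. The space $N$ has a basis of $d^2$ monomials of even degree and $d^2-d$ monomials of odd degree. In this basis $e_{ij}$ is triangular, with diagonal entry $0$ on the even monomials and $1$ on the odd ones. As $e_{ij}$ is idempotent, it has corank $d^2$, and $e_{ij}-1$ has corank $d^2-d$.

In $V=N^3$, take $Z=N\oplus0\oplus0$ and, with $y$ ranging over $N$,
\[
A_s=\{((e_{00}-s)y,\,-y,\,-y)\},\qquad B_i=\{(i\alpha y,\,y,\,0)\},\qquad C_j=\{(j\beta y,\,0,\,y)\}.
\]
Reducing modulo $Z$ shows that $\sigma=0$, and clearly $Z\subseteq A_0+A_1$. Also
\[
Z\cap(A_s+B_i+C_j)=\im(e_{ij}-s).
\]
So $q_0=4d^2$ and $q_1=4(d^2-d)$, while $\gen{Z}=2d^2-d$. Finally,
\[
Z\cap(A_s+B_0+B_1+C_0+C_1)=\im(e_{00}-s)+\im\alpha+\im\beta .
\]
The subspace $\im\alpha+\im\beta$ is spanned by the monomials of positive degree, and $e_{00}$ acts as zero on the one dimensional quotient. The displayed space therefore has codimension $1$ in $Z$ for $s=0$, and codimension $0$ for $s=1$.

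Altogether, $(\mathsf p,\mathsf r,\mathsf h)=(2d,d^2-d,1)$. At this point,
\begin{equation}\label{eq:slack}
\mathsf r+m(m+1)\,\mathsf h-m\,\mathsf p=(d-m)(d-m-1),
\end{equation}
which finishes the proof of Theorem \ref{thm:main}(b).

\subsection{Irreducibility and independence}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Let $n\ge7$, and let $\mathcal C$ be either $\cR_n$ or its closure. Evaluate $\mathsf p$, $\mathsf r$ and $\mathsf h$ on the first seven subspaces. Consider the set of real numbers $d\ge1$ such that some point of $\mathcal C$ has $(\mathsf p,\mathsf r,\mathsf h)=(2d,d^2-d,1)$. It contains every positive integer, as we see by padding the examples above with zero subspaces. It contains nothing else, because \eqref{eq:slack} is negative when $m<d<m+1$. An infinite discrete subset of $\mathbb{R}$ is not semialgebraic, so by the Tarski--Seidenberg theorem neither is $\mathcal C$.

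The rank functions of arrangements in a one dimensional space already span $\mathbb{R}^{2^n-1}$. So the closed cone $\cR_n^\vee$ contains no line, and it is generated by its extremal rays. If there were only finitely many of these, the closure of $\cR_n$ would be polyhedral, hence semialgebraic. Thus there are infinitely many.

Now let $n=7$. By part (a), the substitutions into inequalities for at most six subspaces generate a polyhedral subcone of $\cR_7^\vee$. An extremal ray of $\cR_7^\vee$ which lies in this subcone is also extremal there, so only finitely many do.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Future directions}\label{sect:future}

The proof of Theorem \ref{thm:main}(a) shows that the list of inequalities for six subspaces is finite without exhibiting it. It also shows that only finitely many cones occur as the field varies, but it does not compare them.

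\begin{question}
Is $\cR_6$ the same over every field? Can its facets be read off from the object $G$ of Proposition \ref{prop:res}?
\end{question}

The cone $\cR_n$ is closed for $n\le6$ by Theorem \ref{thm:main}, and it is not closed for $n\ge20$ by \cite{Sun}. Our examples do not decide the cases in between.

\begin{question}
Is $\cR_7$ closed?
\end{question}

We have not shown that the inequalities \eqref{eq:main} are themselves irreducible. The irreducible inequalities in Theorem \ref{thm:main}(c) come from a convexity argument, which gives independence from fewer subspaces only when $n=7$.

\begin{question}
Which irreducible inequalities occur as summands of \eqref{eq:main}? For each $n\ge8$, are there infinitely many irreducible inequalities independent of those for fewer subspaces?
\end{question}

\end{document}
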